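\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{A proof of the slow variation conjecture\\ for profiles of vertex-transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For an infinite vertex-transitive graph $G$, let $\Lambda(n)$ be the smallest Dirichlet eigenvalue, and $\Phi(n)$ the smallest ratio of boundary to volume, of a set of at most $n$ vertices. We show that whenever $G$ has superpolynomial growth,
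\[
  \lim_{n\to\infty}\frac{\Lambda(2n)}{\Lambda(n)}=1,
\]
and $\Phi$ is within a constant factor of a slowly varying function. This proves a conjecture made by Hutchcroft in 2024 and, for $\Lambda$, the stronger form that he also proposed.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an infinite, connected, locally finite, vertex-transitive graph. Let $P$ be the transition matrix of simple random walk on $G$, and let $L=I-P$. For a finite nonempty $A\subset V$, write $\lambda_1(A)\le\lambda_2(A)\le\cdots$ for the eigenvalues of the submatrix of $L$ indexed by $A$, and put $\partial A=\sum_{x\in A,\,y\notin A}P(x,y)$. This note concerns the \emph{spectral profile} and the \emph{isoperimetric profile},
\[
  \Lambda(n)=\inf_{|A|\le n}\lambda_1(A),
  \qquad
  \Phi(n)=\inf_{|A|\le n}\frac{\partial A}{|A|}\;.
\]
Both are positive and non-increasing. Such a function $h$ is \emph{slowly varying} if $h(2n)/h(n)\to1$, and \emph{roughly slowly varying} if it is within a constant factor of a slowly varying function.

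If $G$ has polynomial growth of degree $d$, then $\Lambda(n)\asymp n^{-2/d}$ and $\Phi(n)\asymp n^{-1/d}$. Otherwise $G$ is said to have \emph{superpolynomial growth}. In that case the inequality of Coulhon and Saloff-Coste~\cite{CSC} and its extension to transitive graphs show that both profiles decay more slowly than any power of $n$. Doubling $n$ therefore has little effect at most scales. This says nothing about any particular scale, and profiles of groups are known to be very flexible~\cite{BZ}. In 2024 Hutchcroft~\cite[Conjecture~1.11]{Hut} conjectured that they are nevertheless regular at all scales:
\begin{quote}
On every vertex-transitive graph of superpolynomial growth, $\Lambda$ and $\Phi$ are roughly slowly varying.
\end{quote}
He also proposed the stronger statement in which the word ``roughly'' is dropped. His motivation was a question of Lyons, Peres, Sun and Zheng~\cite{LPSZ} about random walks, and he showed that the conjecture implies superpolynomial small-ball estimates~\cite[Corollary~1.10]{Hut}. As evidence he pointed to the examples whose profiles have been computed, and to the structure theory of approximate groups~\cite{BGT,TT}. He also established regularity for some groups whose profiles are unknown, such as the first Grigorchuk group.

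We prove the conjecture, and for the spectral profile we prove its stronger form.

\begin{theorem}\label{thm:main}
Let $G$ be a connected, locally finite, vertex-transitive graph of superpolynomial growth. Then
\begin{enumerate}
\item $\Lambda$ is slowly varying;
\item $\limsup_{n\to\infty}\Phi(n)/\Phi(Kn)\le2$ for every $K\ge1$, and $\Phi$ is roughly slowly varying.
\end{enumerate}
\end{theorem}

Item~1 comes from a property of all finite sets, whether extremal or not. For domains in $\R^d$, the Payne--P\'olya--Weinberger inequality~\cite{PPW} gives $\lambda_2/\lambda_1\le1+4/d$. Hua and Yadin~\cite{HY} proved universal inequalities of this type, with constants depending on the graph, for amenable Cayley graphs. We show that under superpolynomial growth the ratio behaves as though $d$ were infinite.

\begin{theorem}\label{thm:ratio}
Let $G$ be as in Theorem~\ref{thm:main}. For every $\eps>0$ and $k\ge2$ there is a $\delta>0$ such that every finite set $A$ with $\lambda_1(A)\le\delta$ satisfies $|A|\ge k$ and $\lambda_k(A)\le(1+\eps)\lambda_1(A)$.
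\end{theorem}

Appendix~\ref{sec:appendix} shows how this happens in the lamplighter graph. Both theorems hold for more general walks, described below. These include every symmetric probability measure with generating support on a finitely generated group of superpolynomial growth, with no moment assumption.

Regev and Shinkar~\cite{RS} studied the \emph{relative mass} $p_{u,v}(t)/p_{u,u}(t)$ of a continuous-time random walk. This ratio is the normalized overlap of two translates of one function, which is why it is at most $1$. Their counterexample to its monotonicity is driven by the effect of independent coordinates on a ratio of heat kernels. The ratio is raised to a power, so its distance from $1$ grows at most linearly in the number of coordinates, while its integral collapses. A similar effect occurs for the overlaps of an arbitrary function. In Section~\ref{sec:square} we show that under superpolynomial growth two independent copies already cause the collapse, which accounts for the factor $2$ in Item~2. In Section~\ref{sec:proof} a variational argument improves $2$ to $1+\eps$ for the spectral profile.

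We do not know whether the same improvement is possible for $\Phi$, so that half of the stronger conjecture remains open.

\subsection{Some basic facts about vertex-transitive graphs}

Fix a vertex $o$ and a closed transitive group $\Gamma$ of automorphisms of $G$. From now on $P$ may be any symmetric, $\Gamma$-invariant stochastic matrix with $P(x,y)\ge w>0$ for all $(x,y)\in E$. Unmarked norms and inner products are those of $\ell^2(V)$. For $f\neq0$ let
\[
  \lambda(f)=\frac{\ip{f}{Lf}}{\|f\|^2}
  =\frac{1}{2\|f\|^2}\sum_{x,y}P(x,y)\,(f(x)-f(y))^2 .
\]

If $G$ is non-amenable, then $\lambda(f)$ is bounded away from $0$. Both profiles then have positive limits, so Theorem~\ref{thm:main} is immediate and Theorem~\ref{thm:ratio} is vacuous. \emph{We therefore assume throughout that $G$ is amenable and has superpolynomial growth.} Amenability means that for all $r$ and $\eps>0$ there is a finite nonempty set $B$ whose $r$-neighborhood has at most $(1+\eps)|B|$ vertices. In particular $\Lambda(n)\le\Phi(n)\to0$.

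The group $\Gamma$ is locally compact and totally disconnected, and its vertex stabilizers are compact and open. Since $G$ is amenable, $\Gamma$ is unimodular~\cite{SW}. We normalize its Haar measure $\mu$, also written $dg$, so that $\mu\{g:gx=y\}=1$ for all $x,y\in V$. For a Cayley graph one can take $\Gamma$ to be the group itself, and then $\mu$ is counting measure.

Let $f\ge0$ be summable with $\|f\|=1$, and write $f_g(x)=f(gx)$ for its translates. We define the \emph{relative mass} of $f$ by
\[
  r_f(x,y)=\int_\Gamma f(gx)f(gy)\,dg .
\]
When $f$ is proportional to the heat kernel $p_{o,\cdot}(t/2)$, this is the ratio $p_{x,y}(t)/p_{x,x}(t)$ of~\cite{RS}. In general, $r_f$ is the Gram matrix of the unit vectors $\xi_x\in L^2(\Gamma)$ given by $\xi_x(g)=f(gx)$. It is thus positive semidefinite with entries in $[0,1]$, and it is $\Gamma$-invariant. For fixed $x$ the map $g\mapsto gx$ sends $\mu$ to counting measure, so
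\begin{equation}\label{eq:basic}
  m(f):=\sum_y r_f(o,y)=\|f\|_1^2,
  \qquad
  \sum_y P(x,y)\,(1-r_f(x,y))=\lambda(f).
\end{equation}
For the same reason,
\begin{equation}\label{eq:m2}
  m_2(f):=\sum_y r_f(o,y)^2=\sum_{x,y}f(x)f(y)\,r_f(x,y)=\int_\Gamma\ip{f}{f_g}^2\,dg .
\end{equation}

\section{Collapse of the relative mass under squaring}\label{sec:square}

Since $r_f\le1$, we always have $m_2(f)\le m(f)$. The goal of this section is to show that if $r_f$ is close to $1$ on edges, then squaring it removes almost all of its total mass.

\begin{lemma}\label{lem:square}
For every $\eta>0$ there is a $\delta>0$ such that every summable $f\ge0$ with $\|f\|=1$ and $\lambda(f)\le\delta$ satisfies $m_2(f)\le\eta\, m(f)$.
\end{lemma}

\begin{remark}
For the heat kernel, $m_2/m=p_{o,o}(2t)/p_{o,o}(t)$. On $\Z^d$ this tends to $2^{-d/2}$, so the growth assumption is needed. For convolution powers on groups, related inverse theorems were proved by Tao~\cite{TaoInv} and, in terms of entropy, by Blachar~\cite{Bla}. The route through approximate groups taken below is that of the flattening lemma of Bourgain and Gamburd~\cite{BG}.
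\end{remark}

We begin by collecting what we need about approximate groups. A \emph{$K$-approximate subgroup} is a symmetric, open, precompact set $H$ containing the identity such that $H^2$ is covered by $K$ left translates of $H$. We use the following three theorems, in each of which $K'$ depends only on $K$.
\begin{enumerate}
\item[(a)] (Tao~\cite[Theorem~5.4]{TaoProd}.) Let $A$ be a nonempty open precompact subset of a unimodular locally compact group, with $\|1_A*1_A\|_{L^2}^2\ge\mu(A)^3/K$. Then $\mu(A\cap gH)\ge\mu(A)/K'$ for some $K'$-approximate subgroup $H$ and some element $g$.
\item[(b)] (Carolino~\cite[Theorem~1.9]{Car}; see~\cite[Theorem~6.10]{TT}.) A $K$-approximate subgroup of a locally compact group is covered by $K'$ left cosets of a subgroup $M$ that has a compact normal subgroup $M_0$ with $M/M_0$ a Lie group.
\item[(c)] (Breuillard, Green and Tao~\cite[Theorem~1.6]{BGT}.) A $K$-approximate subgroup of a discrete group is covered by $K'$ left cosets of a subgroup that has a finite normal subgroup with nilpotent quotient.
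\end{enumerate}

\begin{claim}\label{claim:structure}
For every $K\ge1$ there is a $c>0$ with the following property. Let $A\subset\Gamma$ be nonempty, compact and open, with $\|1_A*1_A\|_{L^2}^2\ge\mu(A)^3/K$. Then there are an open subgroup $N\le\Gamma$, a compact open normal subgroup $N_0$ of $N$ with $N/N_0$ nilpotent, and $g\in\Gamma$, such that $\mu(A\cap gN)\ge c\,\mu(A)$.
\end{claim}

\begin{proof}
All implied constants depend only on $K$. Take $H$ from (a), and apply (b) to it. The group $M$ is locally compact and hence closed. Finitely many of its cosets cover a nonempty open set, so it is open. The Lie group $M/M_0$ is totally disconnected, hence discrete, and so $M_0$ is open too.

If $y\in xH\cap M$, then $xH\cap M\subset y(H^2\cap M)$. Since $H^4$ is covered by $O(1)$ left translates of $H$, it follows that $H^2\cap M$ is an $O(1)$-approximate subgroup of $M$. Apply (c) to its image in $M/M_0$, and let $N$ and $N_0$ be the preimages of the two resulting subgroups. Then $O(1)$ left cosets of $N$ cover $H^2\cap M$. Each set $H\cap xM$ lies in one left translate of $H^2\cap M$, so $O(1)$ left cosets of $N$ cover $H$. The claim now follows from (a) by the pigeonhole principle.
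\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:square}]
Write $r=r_f$ and $m=m(f)$, and suppose that $m_2(f)>\eta m$. Let $\psi(g)=r(o,go)$, so that $\int\psi=m$ and $\int\psi^2=m_2(f)$. For $C\subset\Gamma$ let $q(C)=(\int_C\psi^2)^{1/2}$. We will find a subgroup $N$ as in Claim~\ref{claim:structure} such that
\begin{enumerate}
\item some left coset $C_0$ of $N$ has $q(C_0)^2\ge4\beta m$, where $\beta>0$ depends only on $\eta$;
\item if $\lambda(f)$ is small enough in terms of $\beta$ and $w$, then $N$ has finite index in $\Gamma$.
\end{enumerate}
This suffices. An open subgroup $N$ of finite index acts on $G$ with compact stabilizers and finitely many orbits. By the \v{S}varc--Milnor lemma, $N/N_0$ is then finitely generated and quasi-isometric to $G$. It is nilpotent, so $G$ has polynomial growth, contrary to our assumption.

For Item~1, consider the symmetric compact open sets
\[
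  A=\{\psi\ge\eta/2\},\qquad A'=\{\psi\ge\eta^2/8\}.
\]
From $\eta m<\int\psi^2\le\mu(A)+\eta m/2$ we get $\mu(A)\ge\eta m/2$. Hence $\mu(A')\le8m/\eta^2\le16\mu(A)/\eta^3$. Since $\psi(g^{-1}h)$ is the inner product of $\xi_{go}$ and $\xi_{ho}$, and $\xi_o$ is a unit vector,
\[
  \int_A\int_A\psi(g^{-1}h)\,dg\,dh
  =\Big\|\int_A\xi_{go}\,dg\Big\|_{L^2}^2
  \ge\Big(\int_A\psi\Big)^2\ge\frac{\eta^2}{4}\mu(A)^2 .
\]
As $\psi\le1$, the pairs $(g,h)\in A\times A$ with $g^{-1}h\in A'$ have measure at least $\eta^2\mu(A)^2/8$. That measure equals $\int_{A'}1_A*1_A$, so Cauchy--Schwarz gives
\[
  \|1_A*1_A\|_{L^2}^2\ge\frac{\eta^4\mu(A)^4}{64\,\mu(A')}\ge\frac{\eta^7}{1024}\,\mu(A)^3 .
\]
Claim~\ref{claim:structure} provides a coset $C_0=gN$ with $q(C_0)^2\ge c\,\mu(A)\eta^2/4\ge c\eta^3m/8$, which is Item~1.

For Item~2, the point is that $\psi$ is nearly invariant, so all cosets close to $C_0$ are heavy as well, and there is room for only boundedly many heavy cosets. The matrix $r$ is positive semidefinite, and has norm at most $m$ because its entries are nonnegative and its rows sum to $m$. Thus $\|rv\|^2\le m\ip{v}{rv}$ for every $v\in\ell^2(V)$. By~\eqref{eq:basic}, neighbors $x,y$ satisfy $\|\xi_x-\xi_y\|_{L^2}^2\le2\lambda(f)/w$. Consequently, for every $x$,
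\[
  \|r(x,\cdot)-r(o,\cdot)\|\le\sqrt m\,\|\xi_x-\xi_o\|_{L^2}\le d(o,x)\sqrt{2m\lambda(f)/w}\;,
\]
where $d$ is the graph distance. For $s\in\Gamma$ we have $q(s^{-1}C_0)^2=\int_{C_0}r(so,ho)^2\,dh$, and the triangle inequality yields
\[
  q(s^{-1}C_0)\ge q(C_0)-d(o,so)\sqrt{2m\lambda(f)/w}\;.
\]
Let $S=\{s\in\Gamma:d(o,so)\le1\}$, a symmetric generating set containing the identity. Let $n=\lceil1/\beta\rceil$ and assume that $\lambda(f)\le\beta w/(2n^2)$. Then every coset $C\subset S^nC_0$ has $q(C)^2\ge\beta m$. The sum of $q(C)^2$ over all cosets is $m_2(f)\le m$, so $S^nC_0$ consists of at most $n$ cosets. Hence $S^jC_0=S^{j+1}C_0$ for some $j<n$, and this set must be all of $\Gamma$. So $N$ has finite index.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:ratio}}\label{sec:proof}

We deal with eigenvalues first, and return to $\Phi$ at the end of the section. Call $f:V\to[0,\infty)$ a \emph{weight} if it has finite support and $\|f\|=1$, so that $f^2$ is a probability distribution. For $b:\supp f\to\R$ let
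\[
  D_f(b)=\frac12\sum_{x,y\in\supp f}P(x,y)f(x)f(y)\,(b(x)-b(y))^2 .
\]
Expanding the square gives the usual ground state identity
\begin{equation}\label{eq:ground}
  \ip{fb}{L(fb)}=D_f(b)+\sum_{x\in\supp f}b(x)^2f(x)\,Lf(x).
\end{equation}
We say that $f$ \emph{has gap $\gamma$} if $D_f(b)\ge\gamma\Var_{f^2}(b)$ for all $b$.

\begin{proposition}\label{prop:nogap}
For every $\eps>0$ there is a $\delta>0$ such that no weight $f$ with $\lambda(f)\le\delta$ has gap $\eps\lambda(f)$.
\end{proposition}

\begin{proof}[Proof of Item~1 of Theorem~\ref{thm:main} and of Theorem~\ref{thm:ratio}, given the proposition]
Fix $\eps>0$ and take the corresponding $\delta$. We first show that
\begin{quote}
$(*)$ every finite $A$ with $\lambda_1(A)\le\delta$ contains two disjoint nonempty sets $A_+$ and $A_-$ with $\lambda_1(A_\pm)\le(1+\eps)\lambda_1(A)$.
\end{quote}
Let $f\ge0$ be a unit eigenvector for $\lambda_1(A)$. Replacing $A$ by $\supp f$ does not change $\lambda_1(A)$, so assume that $f>0$ on $A$. The proposition gives a function $b$, of mean zero under $f^2$, with $D_f(b)<\eps\lambda_1(A)\|fb\|^2$. Then $fb$ is nonzero and orthogonal to $f$, and~\eqref{eq:ground} shows that $\lambda_2(A)\le\lambda(fb)\le(1+\eps)\lambda_1(A)$. Let $u\perp f$ be an eigenvector for $\lambda_2(A)$. Its positive and negative parts $u_\pm$ are both nonzero, and
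\[
  \ip{u_\pm}{Lu_\pm}=\lambda_2(A)\|u_\pm\|^2-\ip{u_+}{Pu_-}\le\lambda_2(A)\|u_\pm\|^2 .
\]
So $(*)$ holds with $A_\pm=\supp u_\pm$.

One of the sets $A_\pm$ has at most $|A|/2$ vertices. Hence $\Lambda(n)\le(1+\eps)\Lambda(2n)$ as soon as $\Lambda(2n)<\delta$, and Item~1 follows.

Now suppose that $\lambda_1(A)\le(1+\eps)^{-k}\delta$. Using $(*)$ $k-1$ times, we obtain $k$ disjoint nonempty subsets of $A$, each with first eigenvalue at most $(1+\eps)^k\lambda_1(A)$. Their first eigenvectors are orthogonal, so by the variational principle for sums of eigenvalues, $\lambda_1(A)+\dots+\lambda_k(A)\le k(1+\eps)^k\lambda_1(A)$. Thus $\lambda_k(A)/\lambda_1(A)\le1+k((1+\eps)^k-1)$. Since $\eps$ was arbitrary, Theorem~\ref{thm:ratio} follows.
\end{proof}

To prove the proposition we average translates of a weight $f$. Let $(f_i)_{i\in\mathcal I}$ list the distinct translates of $f$. Each of them equals $f_g$ for $g$ in one coset of the stabilizer of $f$, which is a compact open subgroup. If $\kappa$ denotes the measure of that subgroup, then $\kappa\sum_if_i(x)^2=1$ for every $x$.

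A finitely supported probability distribution $\alpha$ on $\mathcal I$ defines a new weight, the \emph{mixture}
\[
  F=F_\alpha=\Big(\sum_i\alpha_if_i^2\Big)^{1/2}.
\]
By Cauchy--Schwarz, $F(x)F(y)\ge\sum_i\alpha_if_i(x)f_i(y)$, and so
\begin{equation}\label{eq:mix}
  \lambda(F)\le\lambda(f),\qquad D_F(b)\ge\sum_i\alpha_iD_{f_i}(b).
\end{equation}
Choose a random pair $(i,x)$ with probability $\alpha_if_i(x)^2$, and define
\[
  \rho=\frac{\alpha_i}{\kappa F(x)^2},
  \qquad
  J(\alpha)=\E\log\rho=\Ent(F^2)-\Ent(\alpha)-\log\kappa ,
\]
where $\Ent$ is Shannon entropy. We have $\E[1/\rho]\le\sum_xF(x)^2\,\kappa\sum_if_i(x)^2=1$. By Jensen's inequality $J(\alpha)\ge0$. Also, the negative part of $\log\rho$ has mean at most $1$, so
\begin{equation}\label{eq:tail}
  \Pr[\rho>K]\le\frac{J(\alpha)+1}{\log K}\qquad\text{for all }K>1 .
\end{equation}

\begin{claim}\label{claim:mixture}
Let $f$ be a weight with gap $\gamma>0$, and let $\theta>0$. Then there is an $\alpha$ such that $J(\alpha)\le1+\lambda(f)/\theta$ and $F_\alpha$ has gap $\gamma-2\theta$.
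\end{claim}

\begin{claim}\label{claim:drop}
For every $C\ge1$ there is a $\delta>0$ with the following property. Suppose that a weight $f$ and a mixture $F_\alpha$ of its translates both have gap $\gamma$, that $J(\alpha)\le C$, and that $\lambda(f)\le\min(\delta,C\gamma)$. Then $\lambda(F_\alpha)<\lambda(f)-\gamma/100$.
\end{claim}

Together, the claims prove Proposition~\ref{prop:nogap}. Suppose that $f$ has gap $\eps\ell$, where $\ell=\lambda(f)>0$, and set
\[
  \gamma=\frac{\eps\ell}{2},\qquad n=\Big\lceil\frac{200}{\eps}\Big\rceil,\qquad
  \theta=\frac{\gamma}{2n},\qquad C=1+\frac{4n}{\eps}.
\]
Starting from $f$, apply Claim~\ref{claim:mixture} $n$ times, each time to the weight produced by the previous step. All these weights have gap $2\gamma-2n\theta=\gamma$. By~\eqref{eq:mix} they satisfy $\lambda\le\ell\le C\gamma$, and at every step $J\le1+\ell/\theta=C$. Take the $\delta$ of Claim~\ref{claim:drop} for this $C$, which depends on $\eps$ but not on $f$. If $\ell\le\delta$, then $\lambda$ falls by more than $n\gamma/100\ge\ell$ in total. This is impossible, since $\lambda$ is nonnegative.

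The intuition behind the claims is as follows. A bound on $J$ says that the mixture uses a constant fraction of all the translates passing through a typical point. Claim~\ref{claim:mixture} finds such a family that is so well connected that the gap of its members passes to the mixture. This last step resembles the local-to-global arguments used for high-dimensional expanders~\cite{Opp}. If mixing did not lower $\lambda$, the gap would force most members of the family to be nearly equal. There would then be many translates with large overlap, which Lemma~\ref{lem:square} forbids.

\begin{proof}[Proof of Claim~\ref{claim:mixture}]
Let $R$ be the diameter of $\supp f$, and let $B$ be a finite nonempty set whose $R$-neighborhood has at most $2|B|$ vertices. Put $\alpha^0_i=\kappa\sum_{x\in B}f_i(x)^2/|B|$. This is a finitely supported probability distribution with $\alpha_i^0\le\kappa/|B|$, so $\Ent(\alpha^0)\ge\log(|B|/\kappa)$. Its mixture is supported on at most $2|B|$ vertices. Hence $J(\alpha^0)\le\log2<1$.

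Among the probability distributions on $\supp\alpha^0$ that maximize the continuous function
\[
  \Psi(\alpha)=\lambda(F_\alpha)-\theta J(\alpha),
\]
choose one, $\alpha$, with minimal support, and write $F=F_\alpha$. From $\Psi(\alpha)\ge\Psi(\alpha^0)\ge-\theta$ and~\eqref{eq:mix} we get $J(\alpha)\le1+\lambda(f)/\theta$. It remains to establish the gap.

Consider the conditional expectation $T:L^2(\alpha)\to L^2(F^2)$ and its adjoint,
\[
  Tk(x)=\sum_i\frac{\alpha_if_i(x)^2}{F(x)^2}\,k_i,
  \qquad
  (T^*b)_i=\sum_xf_i(x)^2b(x).
\]
For the rest of this proof, norms are taken in these two spaces. Both operators are contractions and preserve means. Let $\sigma$ be the norm of $T$ on functions of mean zero, with $\sigma=0$ if $\alpha$ is a point mass. Every $f_i$ has gap $\gamma$, so~\eqref{eq:mix} gives
\begin{equation}\label{eq:lower}
  D_F(b)\ge\gamma\sum_i\alpha_i\Var_{f_i^2}(b)=\gamma\big(\|b\|^2-\|T^*b\|^2\big).
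\end{equation}
In particular $F$ has gap $\gamma(1-\sigma^2)$, and it is enough to prove that $\gamma\sigma^2\le2\theta$.

We first check that $\sigma<1$. Otherwise $\|Tk\|=\|k\|$ for some nonconstant $k$, which forces $k_i=k_j$ whenever the supports of $f_i$ and $f_j$ meet. We can then write $\alpha=p\alpha'+(1-p)\alpha''$ with $0<p<1$, where $\alpha',\alpha''$ have disjoint supports and so do $F_{\alpha'},F_{\alpha''}$. The entropy of $(p,1-p)$ enters both $\Ent(F^2)$ and $\Ent(\alpha)$ and cancels, so $J(\alpha)=pJ(\alpha')+(1-p)J(\alpha'')$. Moreover,
\[
  \lambda(F_\alpha)=1-\sum_{x,y}P(x,y)\sqrt{F_\alpha(x)^2F_\alpha(y)^2}
\]
is convex in $\alpha$, because the geometric mean is concave. So $\Psi(\alpha)\le p\Psi(\alpha')+(1-p)\Psi(\alpha'')$, and $\alpha'$ is a maximizer with smaller support, a contradiction.

Next, let $k$ have mean zero, let $b=Tk$, and replace $\alpha_i$ by $\alpha_i(1+tk_i)$ for small $t\in\R$. This replaces $F^2$ by $F^2(1+tb)$. At $t=0$, the second derivatives of $\Ent(\alpha)$ and $\Ent(F^2)$ are $-\|k\|^2$ and $-\|b\|^2$. The second derivative of $\sqrt{(1+tb(x))(1+tb(y))}$ is $-(b(x)-b(y))^2/4$, so that of $\lambda(F)$ is $D_F(b)/2$. Since $\alpha$ maximizes $\Psi$,
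\begin{equation}\label{eq:upper}
  D_F(Tk)\le2\theta\big(\|k\|^2-\|Tk\|^2\big).
\end{equation}
If $\sigma=0$ there is nothing to prove. Otherwise take a unit vector $k$ of mean zero with $T^*Tk=\sigma^2k$. Then~\eqref{eq:lower} and~\eqref{eq:upper} read
\[
  \gamma\,\sigma^2(1-\sigma^2)\le D_F(Tk)\le2\theta\,(1-\sigma^2).
\]
Dividing by $1-\sigma^2$ gives $\gamma\sigma^2\le2\theta$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:drop}]
Write $F=F_\alpha$, and suppose that $\lambda(f)-\lambda(F)\le\gamma/100$. Apply~\eqref{eq:ground} to the weight $F$ and the function $b=f_i/F$, and average over $i$. Since $\sum_i\alpha_if_i^2/F^2=1$ on $\supp F$, we obtain
\[
  \sum_i\alpha_iD_F(f_i/F)=\lambda(f)-\lambda(F).
\]
Now $\Var_{F^2}(f_i/F)=1-\ip{f_i}{F}^2$ and $F$ has gap $\gamma$. Thus $\E[1-\ip{f_i}{F}^2]\le1/100$, and by Markov's inequality,
\begin{equation}\label{eq:close}
  \Pr\big[\ip{f_i}{F}^2\ge0.9\big]\ge0.9 .
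\end{equation}

We next show that $f$ has a typical order of magnitude. The inequality $\sqrt{st}\,|\log s-\log t|\le|s-t|$, valid for $s,t>0$, gives $D_f(\log f)\le\lambda(f)$. Since $f$ has gap $\gamma$, it follows that $\Var_{f^2}(\log f)\le C$. Let $\log a$ be the mean of $\log f$ under $f^2$, and fix $K=K(C)>1$ so large that
\[
  \frac{C}{\log^2K}+\frac{C+1}{\log K}+\frac1K\le0.01 .
\]
By Chebyshev's inequality, the vertices where $f\notin[a/K,Ka]$ have $f^2$-mass at most $C/\log^2K$. The same holds for every $f_i$. Combining this with~\eqref{eq:tail} and with the bound $\E[F(x)^2/f_i(x)^2]\le1$, we find that with probability at least $0.99$,
\[
  \alpha_i\le\kappa KF(x)^2\le\kappa K^2f_i(x)^2\le\kappa K^4a^2 .
\]
Let $U$ be the set of $i\in\supp\alpha$ with $\ip{f_i}{F}^2\ge0.9$ and $\alpha_i\le\kappa K^4a^2$. In view of~\eqref{eq:close} we have $\alpha(U)\ge1/2$, and so $\kappa|U|\ge1/(2K^4a^2)$. For $i,j\in U$, decomposing along $F$ and its orthogonal complement shows that $\ip{f_i}{f_j}\ge0.9-0.1$. Fixing $i\in U$ and translating $f_i$ back to $f$, we conclude that
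\begin{equation}\label{eq:many}
  \mu\{g:\ip{f}{f_g}\ge0.8\}\ge\frac1{2K^4a^2}.
\end{equation}

Finally we remove the small values of $f$, which could make $\|f\|_1$ large. Let $h=(f-a/K^2)_+$. Treating the vertices with $f<a/K$ and those with $f\ge a/K$ separately, we get
\[
  \|f-h\|^2\le\frac{C}{\log^2K}+\frac1{K^2}\le0.01 .
\]
Therefore $0.9\le\|h\|\le1$ and $\ip{h}{h_g}\ge\ip{f}{f_g}-0.2$ for all $g$. Also $h\le K^2f^2/a$, so $\|h\|_1\le K^2/a$. By~\eqref{eq:basic}, \eqref{eq:m2} and~\eqref{eq:many}, the weight $\bar h=h/\|h\|$ satisfies
\[
  \frac{m_2(\bar h)}{m(\bar h)}
  =\frac{\int\ip{h}{h_g}^2\,dg}{\|h\|^2\,\|h\|_1^2}
  \ge\frac{0.36}{2K^4a^2}\cdot\frac{a^2}{K^4}>\frac1{6K^8}.
\]
Truncation does not increase differences, so $\lambda(\bar h)\le\lambda(f)/0.81\le2\delta$. If $\delta$ is small enough in terms of $K$, this contradicts Lemma~\ref{lem:square} with $\eta=1/(6K^8)$.
\end{proof}

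\paragraph{The isoperimetric profile.}
It remains to prove Item~2 of Theorem~\ref{thm:main}. Here squaring the relative mass amounts to intersecting a set with a random translate of itself. Fix $K\ge1$ and $0<\eps<1$. Choose $A$ with $|A|\le Kn$ and $\partial A/|A|\le(1+\eps)\Phi(Kn)$, and let $f=1_A/\sqrt{|A|}$. Then $m(f)=|A|$ and $\lambda(f)=\partial A/|A|$. For large $n$, Lemma~\ref{lem:square} with $\eta=\eps/K$ gives $m_2(f)\le\eps n$.

Let $A_g=A\cap g^{-1}A$. Then
\[
  \int|A_g|\,dg=|A|^2,\qquad
  \int|A_g|^2\,dg=|A|^2m_2(f),\qquad
  \int\partial A_g\,dg\le2|A|\,\partial A .
\]
The second identity is~\eqref{eq:m2}. For the inequality, note that a pair $(x,y)$ contributes to $\partial A_g$ only if $x,gx\in A$ and either $y\notin A$ or $gy\notin A$. Each of the two alternatives contributes $|A|\,\partial A$ to the integral.

Choose $g$ at random with density $|A_g|/|A|^2$. Then $\E|A_g|\le\eps n$, so $|A_g|\le n$ with probability at least $1-\eps$. Therefore
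\[
  (1-\eps)\,\Phi(n)\le\E\,\frac{\partial A_g}{|A_g|}\le\frac{2\,\partial A}{|A|}\le2(1+\eps)\,\Phi(Kn),
\]
which proves that $\limsup_n\Phi(n)/\Phi(Kn)\le2$.

Since this bound does not depend on $K$, we can choose integers $n_1<n_2<\cdots$ with $n_{j+1}/n_j$ tending to infinity so slowly that $\Phi(n_j)\le3\Phi(n_{j+1})$ for all $j$. Define $\tilde\Phi$ by setting $\tilde\Phi(n_j)=\Phi(n_j)$ and interpolating $\log\tilde\Phi$ linearly in $\log n$. For $n\ge n_1$ it is within a factor $3$ of $\Phi$. The slopes of the interpolation are at most $\log3/\log(n_{j+1}/n_j)$ in absolute value, and these tend to $0$. So $\tilde\Phi$ is slowly varying, and Theorem~\ref{thm:main} is proved. \qed

\appendix
\section{Appendix: An example in the lamplighter graph}\label{sec:appendix}

In the lamplighter graph over $\Z$, the small gap promised by Theorem~\ref{thm:ratio} comes from a lamp that is rarely toggled. Suppose that the lamplighter steps left, steps right, or toggles the current lamp, each with probability $1/3$. Let $A$ be the set of states in which the lamplighter and all lit lamps are in $\{1,\dots,R\}$. The first eigenvector $f$ of $A$ depends only on the position $z$ of the lamplighter, and is proportional to $\sin(\pi z/(R+1))$. Hence
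\[
  \lambda_1(A)=\frac23\Big(1-\cos\frac{\pi}{R+1}\Big)\asymp R^{-2}.
\]
Let $b=\pm1$ record the state of the lamp at $1$. Then $fb\perp f$, and by~\eqref{eq:ground},
\[
  \lambda_2(A)-\lambda_1(A)\le D_f(b)=\frac23\cdot\frac{2}{R+1}\sin^2\frac{\pi}{R+1}\asymp R^{-3}.
\]
Thus $\lambda_2(A)/\lambda_1(A)=1+O(1/R)$. As in~\cite{RS}, the effect of one lamp is measured by the time that a conditioned walk spends there: $D_f(b)$ is twice the toggling probability times the fraction of time spent at position $1$ by the walk conditioned to stay in $A$.

\end{document}
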